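\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}
\newtheorem{Fact}{Fact}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}
\renewcommand{\gg}{{\mathfrak{g}}}
\newcommand{\hh}{{\mathfrak{h}}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ad}{ad}

\title{Spectrum of quantum KdV hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
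The quantum KdV hamiltonians of a simple Lie algebra $\gg$ are
commuting operators on Fock modules. The ODE/IM correspondence
predicts that their eigenvalues are WKB periods of affine opers. We
prove this for simply laced $\gg$, for all local hamiltonians and
all excited states. For generic parameters the joint spectrum in
degree $n$ is simple, and the period map is a bijection onto it from
the set of monodromy-free affine Miura opers of degree $n$. The proof
identifies the KdV hamiltonians with the higher hamiltonians of a
two-point affine Gaudin model, as conjectured by Feigin and Frenkel,
and then determines the whole spectrum of that model.
\end{abstract}
\maketitle

\section{Introduction.}
Let $\gg$ be a simply laced simple complex Lie algebra with rank
$\ell$, Coxeter number $h$, Weyl group $W$, Weyl vector $\rho$ and
highest root $\theta$. We identify the Cartan subalgebra $\hh$ with
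$\hh^*$ so that roots have square length $2$. The affine Kac--Moody
algebra $\hat\gg$ has Chevalley generators $e_i,f_i$ and simple roots
$\alpha_i$, $0\le i\le\ell$. Its weights form the space
$\hh\oplus\cc\Lambda_0\oplus\cc\delta$, and a bar denotes the
projection to $\hh$. Put $\hat Q_+=\sum\mathbb Z_{\ge0}\alpha_i$,
$\hat\rho=\rho+h\Lambda_0$ and $C(\mu)=(\mu,\mu+2\hat\rho)$. Let $E$
be the multiset of positive exponents of $\hat\gg$. Parameters are
\emph{generic} if they avoid a countable union of hypersurfaces.

Let $\pi_0$ be the Heisenberg vertex algebra of $\hh$, with
translation operator $T$, and let
$\pi_\xi=\bigoplus_{n\ge0}\pi_\xi[n]$, $\xi\in\hh$, be its Fock
modules. For Heisenberg and affine vertex algebras, $A_{[n]}$ denotes
the Fourier modes of a state $A$ on the cylinder, where a generator
$b$ has the field $\sum b_ne^{-n\sigma}$. We have $(TA)_{[0]}=0$ and
$[A_{[0]},B_{[n]}]=(A_{(0)}B)_{[n]}$.

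For $\beta\ne0$ consider the screening operators
$\pi_0\to\pi_{\beta\bar\alpha_i}$, $0\le i\le\ell$, i.e. the residues
of the corresponding vertex operators. Let
$\mathcal I_\beta\subset\pi_0/T\pi_0$ be spanned by the classes of
positive conformal weight which all of them send to $\im T$. The
operators $I_{[0]}$, $I\in\mathcal I_\beta$, are the \emph{quantum KdV
hamiltonians}.

\begin{Fact}\label{kdv}\cite{FF1} For generic $\beta$ these operators
commute, and $\mathcal I_\beta$ has a basis of elements of conformal
weights $j+1$, $j\in E$. In the variables $\beta b$, $b\in\hh$, a
suitable basis tends to the classical mKdV hamiltonians as $\beta\to0$.
\end{Fact}

We shall describe their spectrum by differential operators. Let
$p_{-1}=\sum_{i=0}^\ell f_i$, and let $p_j$, $j\in\pm E$, be a basis
of its centralizer in the loop algebra, with $p_j$ of principal degree
$j$. Let $u(z)$ be a weight-valued function and $\phi=(u,\delta)$.

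\begin{Fact}\label{oper}\cite{DS,LVY1} Modulo the center of $\hat\gg$,
a gauge transformation from $\exp\hat{\mathfrak n}_+$ takes the Miura
oper $\p_z+p_{-1}-u$ to the form
$$\p_z+p_{-1}-\frac{\phi}{h}\hat\rho+\sum_{j\in E}v_j(u)p_j.$$
Here $v_j$ is a differential polynomial in $\bar u,\phi$ of weight
$j+1$, where $\bar u,\phi,\p_z$ have weight $1$. Gauge equivalent
operators have the same $v_j$ modulo the image of $\p_z-j\phi/h$.
\end{Fact}

Fix $k\in\cc$ and $\lambda\in\hh$, and set
$$\beta^2=\frac{k+h}{k+h+1},\quad
\xi=(\beta^{-1}-\beta)(\lambda+\rho),\quad
\hat\lambda=\lambda+k\Lambda_0,\quad \PP=z^k(z-1).$$
Put $\lambda_1=\Lambda_0$ and $\lambda_x=0$ for $x\ne0,1$. Let $\Op_n$
be the set of rational functions
\begin{equation}\label{miura}
u=\frac{\hat\lambda}{z}+\frac{\Lambda_0}{z-1}
-\sum_{x\in\cc^\times}\frac{\gamma_x}{z-x},\qquad
\gamma_x\in\hat Q_+,\quad\sum_x\gamma_x=n\delta,
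\end{equation}
such that $C(\lambda_x-\gamma_x)=C(\lambda_x)$ and the connection
\begin{equation}\label{conn}
\p_z+f_1+\dots+f_\ell+\zeta\PP(z)e_\theta-\bar u(z)
\end{equation}
has trivial monodromy in the adjoint group around every
$x\in\cc^\times$, for all $\zeta$. The first condition only fixes the
$\delta$-component of $\gamma_x$, which (\ref{conn}) does not see.
The \emph{periods} of $u$ are
$$\Pi_j(u)=\int_{\Gamma_0}\PP^{-j/h}v_j(u)\,dz,\qquad j\in E,$$
where $\Gamma_0$ is the Pochhammer contour around $0$ and $1$. We will
see that the integrand has no residues at the other poles.

\begin{Theorem}\label{main} Let $k$ be generic. There are a basis
$I_j$, $j\in E$, of $\mathcal I_\beta$ and constants $c_j$, independent
of $\lambda$, such that the operators $\mathbf I_j=(I_j)_{[0]}+c_j$
have the following properties.
\begin{enumerate}
\item For every $\lambda$, the eigenvalue of $\mathbf I_j$ on the
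highest vector of $\pi_\xi$ is
$\Pi_j\big(\hat\lambda/z+\Lambda_0/(z-1)\big)$.
\item For generic $\lambda$ and every $n$, the joint spectrum of the
$\mathbf I_j$ on $\pi_\xi[n]$ is simple, and
$u\mapsto(\Pi_j(u))_{j\in E}$ is a bijection from $\Op_n$ onto this
spectrum.
\end{enumerate}
\end{Theorem}

\begin{Corollary} For generic $k$ and $\lambda$ we have
$\sum_n|\Op_n|\,q^n=\prod_{m\ge1}(1-q^m)^{-\ell}$.
\end{Corollary}

\begin{Remark} For $\gg=sl_2$ and $\bar u=a\alpha_1$, the connection
(\ref{conn}) is the equation $\psi''=(a^2-a'+\zeta z^k(z-1))\psi$.
For $n=0$ a change of variable turns it into the anharmonic oscillator
of Dorey--Tateo \cite{DT} and Bazhanov--Lukyanov--Zamolodchikov
\cite{BLZ1}. Assertion (1) is the ODE/IM correspondence for the vacuum
eigenvalues of local hamiltonians. In higher rank it has been tested
by computing the first few hamiltonians, for example up to conformal
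weight $6$ for $E_6$ in \cite{IIK}. The spectral determinants of such
connections are known to solve Bethe equations \cite{MRV}, but this
does not identify eigenvalues of operators on $\pi_\xi$.
\end{Remark}

\begin{Remark} The description of excited states by the opers
(\ref{miura}) goes back to Feigin and Frenkel \cite{FF3}. For $sl_2$
it is also conjectured and studied in \cite{BL,FJM,MMR}. A second
conjectural description uses the ``monster potentials'' of
\cite{BLZ2,FF3}, whose enumeration is studied in \cite{CM}. We prove
nothing about that family or about the non-local hamiltonians, and we
do not compute the constants $c_j$.
\end{Remark}

\begin{Remark} For finite-dimensional $\gg$, Rybnikov \cite{R} showed
that different constructions of higher Gaudin hamiltonians agree,
because commuting with a quadratic element determines them. We follow
this principle in Lemma~\ref{coset}. There, commuting with the
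quadratic hamiltonians forces the higher affine Gaudin hamiltonians
to be the KdV hamiltonians.
\end{Remark}

Section~2 introduces the affine Gaudin model and states the auxiliary
Theorem~\ref{gaudin} on its higher hamiltonians. We deduce
Theorem~\ref{main} in section~3 and prove Theorem~\ref{gaudin} in
section~4.

\section{Gaudin model}
Let $Z\subset\cc$ be finite. At each $x\in Z$ place a
$\hat\gg$-module of level $k_x$ from the category $\mathcal O$. Put
$\PP=\prod(z-x)^{k_x}$ and $\phi=\PP'/\PP$. The quadratic hamiltonians
act on the tensor product of these modules:
$$\HH(z)=\sum_x\Big(\frac{C^{(x)}}{2(z-x)^2}+\frac{\HH_x}{z-x}\Big),
\qquad \HH_x=\sum_{y\ne x}\frac{\Xi^{(xy)}}{x-y}.$$
Here $C$ is the Casimir operator and $\Xi$ is the canonical tensor of
$\hat\gg$.

Let $\VV=\bigotimes V^{k_x}$ be the product of the universal affine
vertex algebras. We write $a^{(x)}$ for $a^{(x)}_{-1}|0\rangle$. From
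now on, $\sum_b$ is a sum over an orthonormal basis of $\gg$. We have
$[\HH_x,A_{[0]}]=(H_xA)_{[0]}$ for the following derivations of $\VV$:
$$H_x=\sum_{y\ne x}\frac{\Theta_{xy}}{x-y},\qquad
\Theta_{xy}=\sum_b(b^{(x)}b^{(y)})_{(0)}-k_xT^{(y)}-k_yT^{(x)}.$$

Let $\mathcal V$ be the vertex algebra freely generated by elements
$\p^nJ_a$, linear in $a\in\gg$, and central $T$-invariant elements
$\p^n\phi$, with
\begin{equation}\label{JJ}
[J_a(z)\,{}_s\,J_{a'}(w)]=-\big(J_{[a,a']}+s(a,a')\phi\big)[z,w].
\end{equation}
Here $[A\,{}_s\,B]=\sum_n s^nA_{(n)}B/n!$, $F(z)=e^{z\p}F$ and
$F[z,w]=(F(z)-F(w))/(z-w)$. The substitution
$J_a=\sum_xa^{(x)}/(z-x)$, $\p=\p_z$ turns any $X\in\mathcal V$ into a
$\VV$-valued rational function, also denoted $X(z)$.

A \emph{contour} is a closed path in $\cc\setminus Z$ with a
single-valued branch of $\log\PP$ along it.

\begin{Theorem}\label{gaudin} There are elements $S_j\in\mathcal V$,
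$j\in E$, each the sum of a state of conformal weight $j+1$ and a
differential polynomial in $\phi$, with the following properties.
Put $S_j(\Gamma)=\int_\Gamma\PP^{-j/h}S_j(z)\,dz\in\VV$.
\begin{enumerate}
\item For all points, levels and contours, $H_xS_j(\Gamma)\in T\VV$,
and the operators $S_j(\Gamma)_{[0]}$ commute with each other and with
$\HH(z)$.
\item On a product of singular vectors of weights $\mu_x$, the operator
$S_j(\Gamma)_{[0]}$ acts by $\int_\Gamma\PP^{-j/h}v_j(u)dz$, where
$u=\sum\mu_x/(z-x)$.
\item The polynomials $P_j$ obtained from $v_j$ by taking $\phi=0$ and
$\bar u$ constant are linearly independent and generate $\cc[\hh]^W$.
\end{enumerate}
\end{Theorem}

Such hamiltonians were conjectured by Lacroix, Vicedo and Young
\cite{LVY1}, following \cite{FFR,FF3}. They were constructed for
$j\le2$ and $\gg=sl_r$ in \cite{LVY2}, and for $j=3$ and $\gg=sl_2$ in
\cite{FY}. We need all exponents.

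By \emph{hamiltonians} we mean all $\HH(z)$ and $S_j(\Gamma)_{[0]}$.
They commute with homomorphisms of the modules at the marked points.
Each of them is holomorphic in the position $y\in\mathbb P^1$ of a
point of level $0$, as long as $y$ avoids $z$, respectively $\Gamma$.
At $y=x\in Z$ we get the model with the tensor product of the two
modules at $x$. At $y=\infty$ the hamiltonians act on the other factors
only. A point carrying the trivial module can be added or omitted, so a
joint eigenvalue for $Z$ also makes sense for any larger set.

We denote by $\chi_u$ the joint eigenvalue on a product of singular
vectors as in (2). In particular,
\begin{equation}\label{quad}
\chi_u(\HH(z))=\tfrac12(u,u)-(\hat\rho,u').
\end{equation}
Verma modules are denoted by $M_\mu$. A vector in a product of highest
weight modules has \emph{depth} $\gamma$ if its weight is the sum of
the highest weights minus $\gamma$.

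\section{Proof of Theorem~\ref{main}.}
Throughout this section $k$ and $\lambda$ are generic. In particular,
the numbers $1,(\hat\lambda,\alpha_0),\dots,(\hat\lambda,\alpha_\ell)$
are linearly independent over $\mathbb Q$. Let $L$ be the irreducible
module of highest weight $\Lambda_0$. Then $M_{\hat\lambda}\otimes L$
is a direct sum of modules $M_{\hat\lambda+\nu}$, where $\nu$ runs over
the weights of $L$ with multiplicities, and the Casimir operator
separates different $\nu$. Let $U_n$ be the space of singular vectors
of depth $n\delta$. Its dimension is the multiplicity of
$\Lambda_0-n\delta$ in $L$, which is $\dim\pi_\xi[n]$ \cite{Ka}.

Let $\W\subset\pi_0$ be the common kernel of the screening operators
with $i\ne0$, and let $V^k(\mu)$ denote Weyl modules.

\begin{Fact}\label{acl}\cite{ACL,AF} The commutant of the diagonal
currents in $V^k\otimes L$ is $\W$. For dominant integral $\mu\in\hh$,
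$$V^k(\mu)\otimes L=\bigoplus_{\mu'}V^{k+1}(\mu')\otimes\W_{\mu,\mu'}.$$
Here $\mu'$ runs over the dominant weights congruent to $\mu$ modulo
the root lattice, and $\W_{\mu,\mu'}$ is the irreducible $\W$-submodule
of $\pi_{\mu/\beta-\beta\mu'}$ generated by the highest vector. Generic
Fock modules are irreducible over $\W$.
\end{Fact}

\begin{Lemma}\label{coset} Place $M_{\hat\lambda}$ at $0$ and $L$ at
$1$. There are a basis $I_j$ of $\mathcal I_\beta$, constants $c_j$
independent of $\lambda$, and isomorphisms $U_n\simeq\pi_\xi[n]$ which
take $S_j(\Gamma_0)_{[0]}$ to $(I_j)_{[0]}+c_j$.
\end{Lemma}
\begin{proof}
Let $X$ be the image of $S_j(\Gamma_0)$ in $V^k\otimes L$. Add a point
$y$ of level $0$. Then $X$ is replaced by $X+y^{-1}X_1+\dots$, and
modulo $\im T$ we can write $X_1=\sum_bb^{(y)}\otimes Y_b$. Put
$\Theta=\Theta_{y0}+\Theta_{y1}$. The first two terms of the relation
$H_yS_j(\Gamma_0)\in\im T$ are
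\begin{equation}\label{two}
\Theta X\in\im T,\qquad \Theta_{y1}X+\Theta X_1\in\im T.
\end{equation}

Write $b^\Delta=b^{(0)}+b^{(1)}$. The first relation says that
$\sum_{n\ge0}(-T)^nb^\Delta_nX/n!=0$, that is, $X_{(0)}b^\Delta=0$.
Write $T=T'+T''$, where $T'$ comes from the diagonal Sugawara vector.
Since $X_{(0)}$ kills this vector, $T'X\in\im T$. A translation
operator is injective in nonzero conformal weights. So by
Fact~\ref{acl}, $V^k\otimes L$ is the direct sum of $V^{k+1}+\W$ and a
free $\cc[T',T'']$-module, and the component of $X$ in the free module
lies in $\im T$. The zero modes of its component in $V^{k+1}$ are
central in the completed enveloping algebra at a non-critical level,
hence are scalars \cite[\S4.3]{Fr}. Thus $X_{(0)}=(I_j)_{(0)}$ and
$X_{[0]}=(I_j)_{[0]}+c_j$ for some $I_j\in\W$ of conformal weight $j+1$.

In the second relation (\ref{two}) take the component of conformal
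weight $1$ at the point $y$. It shows that $b_0^{(1)}X$ lies in
$\im T+\sum_a\im a^\Delta_{-1}$. By skew-symmetry so does
$X_{(0)}b^{(1)}$. Now $b^{(1)}=b^\Delta/(k+1)+b\otimes\Phi$, where
$\Phi$ is the highest vector of
$\W_{0,\theta}\subset\pi_{\beta\bar\alpha_0}$. Factoring out the
negative diagonal modes, we get $(I_j)_{(0)}\Phi\in\im T''$. By
skew-symmetry again, the screening operator with $i=0$ sends $I_j$ to
$\im T$. Hence $I_j\in\mathcal I_\beta$.

The eigenvalue of $X_{[0]}$ on $U_0$ is a polynomial in $\lambda$ with
leading term $P_j(\lambda)\int_{\Gamma_0}\PP^{-j/h}z^{-j-1}dz$. This
beta integral is nonzero because $k\notin\mathbb Q$ and $h\nmid j$.
So the $I_j$ are linearly independent, and they form a basis by
Fact~\ref{kdv}.

Finally, $\bigoplus U_n$ is a $\W$-module with the character of a Fock
module. The action of zero modes on $U_0$ is polynomial in $\lambda$.
For dominant integral $\lambda$, and hence for all $\lambda$, it is
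their action on the highest vector of $\pi_{(\beta^{-1}-\beta)\lambda}$.
So for generic $\lambda$ the two modules are isomorphic. Passing to the
cylinder with the conformal vector of $\W$ adds
$(\beta^{-1}-\beta)\rho$ to the highest weight, which gives $\xi$.
\end{proof}

\begin{Lemma}\label{simple} The joint spectrum of the $\mathbf I_j$ on
$\pi_\xi[n]$ is simple.
\end{Lemma}
\begin{proof}
Simplicity is an open condition. By Fact~\ref{kdv} it suffices to check
it for the limits of the rescaled hamiltonians as $\beta\to0$, which
are the quadratic parts of the mKdV hamiltonians. Linearizing the zero
curvature equations \cite{DS} at $0$ gives the flows
$\dot u=\pm\ad(p_{-j})\ad(p_{-1})^{-j}\p^ju$, with the inverse taken on
$\im\ad p_{-1}$.

Set the loop variable equal to $1$. By \cite{Ko1}, the $p_{-j}$ then
span a Cartan subalgebra $\mathfrak a$ of $\gg$, on which
$\exp(2\pi i\ad\rho/h)$ acts as a Coxeter element. The sums of root
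vectors of $\mathfrak a$ over the $\ell$ orbits of this automorphism
form a basis of $\hh$ which diagonalizes the flows. So the monomials in
the corresponding oscillators are eigenvectors. The oscillator of
degree $m$ attached to the orbit of a root $\sigma$ contributes
$$\sigma(p_{-j})\,\tau^j,\qquad \tau=m/\sigma(p_{-1}),$$
to the $j$th eigenvalue, up to a sign depending only on $j$.

It is enough to show that these functions of $j$ are linearly
independent. The shift $j\mapsto j+h$ separates different values of
$\tau^h$. For a fixed value, choose each $\sigma$ in its orbit so that
$\tau$ is the same for all of them. We obtain distinct roots which are
real and positive on $\tau p_{-1}$. For $h=2$ there is at most one.
For $h>2$ they vanish on the imaginary part of $\tau p_{-1}$, a nonzero
vector of the Coxeter plane, and so are mutually orthogonal
\cite[\S3.17--3.19]{Hu}. Hence they are linearly independent on
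$\mathfrak a$.
\end{proof}

The next lemma holds for arbitrary points and weights $\lambda_x$,
$x\in Z$. We put $\lambda_x=0$ for $x\notin Z$. Its proof uses only
assertion (1) of Theorem~\ref{gaudin}.

\begin{Lemma}\label{liouville} Every joint eigenvalue $\ep$ in depth
$\gamma$ of $V=\bigotimes M_{\lambda_x}$ equals $\chi_u$ for some
$u=\sum_{x\in\cc}(\lambda_x-\gamma_x)/(z-x)$ with $\gamma_x\in\hat Q_+$
and $\sum\gamma_x\le\gamma$.
\end{Lemma}
\begin{proof}
We use induction on $\gamma$. Put the Verma module $M_0$, with highest
vector $v_0$, at a variable point $y\in\mathbb P^1$. Let $K$ be the
depth $\gamma$ part of the kernel of $V\otimes M_0\to V$.

Suppose that $\ep$ occurs in $K$ for some $y$. If $y=\infty$, it occurs
in $V$ in smaller depth. Otherwise, filter the module at $y$ by highest
weight modules. We find $\ep$ in smaller depth in a product of Verma
modules with a lowered weight at $y$. In both cases induction applies.

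Suppose that $\ep$ never occurs in $K$, and let $\psi\in V$ be an
eigenvector. Near any given $y$ there is a linear combination $A$ of
hamiltonians such that $A-\ep(A)$ is invertible on $K$. So $\psi$ has a
unique lifting $\psi(y)\in V\otimes M_0$ of depth $\gamma$ killed by
$A-\ep(A)$, and it is holomorphic in $y$. By commutativity it is a
joint eigenvector, so it does not depend on $A$. Thus $\psi(y)$ is
holomorphic on $\mathbb P^1$, and $\psi(y)=\psi(\infty)=\psi\otimes v_0$.

The coefficient of $f_iv_0$ in $\HH_y(\psi\otimes v_0)=0$ gives
$\sum_xe_i^{(x)}\psi/(y-x)=0$ for all $y$. Hence $e_i^{(x)}\psi=0$ for
all $i$ and $x$. So $\psi$ is a sum of products of singular vectors,
and each of these has an eigenvalue of the required form.
\end{proof}

To control the poles of $u$ we use B\"acklund transformations, also
known as the reproduction procedure \cite{MV}. Let
$g_i=\exp\int(u,\alpha_i)$, $G'=g_i$ and $r=G'/G$. Then
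\begin{equation}\label{ric}
r'=(u,\alpha_i)r-r^2,
\end{equation}
and the gauge transformation $\exp(re_i)$ takes $u$ to $u-r\alpha_i$.
Its inverse is of the same kind. If $G$ is meromorphic near a point,
the transformation preserves triviality of the monodromy there. At a
point of level $0$ it also preserves the residues of $\PP^{-j/h}v_j$.

Trivial monodromy implies $\Res g_i=0$ for all $i$. Indeed,
(\ref{conn}) is conjugate to $\p_z+\zeta^{1/h}\sum_{i=0}^\ell g_if_i$
with $f_0=e_\theta$, and we take the first order in $\zeta^{1/h}$. For
$u=\tilde u-\alpha_i/(z-t)$ with $\tilde u$ regular at $t$, the
condition $\Res_tg_i=0$ is the \emph{Bethe equation}
$(\tilde u(t),\alpha_i)=0$. When it holds, a B\"acklund transformation
removes the pole. So the monodromy and all the residues at $t$ vanish.

\begin{Lemma}\label{collide} Let $\phi=0$, and let $\gamma\ne0$ lie in
the root lattice of $\gg$. Suppose that
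$\Res_0v_j(\tilde u-\gamma/z)=0$ for all $j$ and all
$\tilde u\in\hh[[z]]$ with $(\tilde u(0),\gamma)=0$. Then
$\gamma=\bar\alpha_i$ for some $0\le i\le\ell$.
\end{Lemma}
\begin{proof}
For constant $\tilde u$ the residue is $-\p_\gamma P_j(\tilde u)$. The
gradients of the $P_j$ span $\hh$ at regular points, so $\gamma^\perp$
is a root hyperplane. Thus $\gamma=m\alpha$ for a root $\alpha$ and an
integer $m\ge1$. Choose $i$ with $(\alpha,\bar\alpha_i)>0$.

Suppose $m=1$ and $\alpha\ne\bar\alpha_i$. These two roots span a plane
of type $A_2$. Let $u_0$ be a generic constant vector orthogonal to it,
and let $w$ take values in it. Modulo derivatives, the part of weight
$3$ in $w$ of $v_j(u_0+w)$ is $q(w)+\kappa\det(w,w')$. Here $q$ is the
cubic term of $P_j(u_0+w)$, an $S_3$-invariant. Take
$\tilde u=u_0+z\omega$ with $\omega$ in the plane. The part of the
residue linear in $\omega$ gives
$$\p_\omega q(\gamma)+2\kappa\det(\omega,\gamma)=0
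\quad\text{for all }\omega.$$
This holds for $\gamma=\alpha$ and $\gamma=\bar\alpha_i$. Rotating
$\bar\alpha_i$ by $120^\circ$, we get it for $\gamma=-\alpha$ as well.
The first term is even in $\gamma$ and the second is odd, so
$\nabla q(\alpha)=0$ and $q=0$. Then no $W$-invariant polynomial has a
cubic term in $w$ at $u_0$. This is false, since such polynomials
realize every $S_3$-invariant jet at $u_0$.

Suppose $m\ge2$, and put
$\gamma'=\gamma-((\gamma,\bar\alpha_i)-1)\bar\alpha_i\ne0$. A
B\"acklund transformation with $G(0)=0$ takes any series with residue
$-\gamma'$ to one with residue $-\gamma$. It preserves the condition
$(\tilde u(0),\gamma)=0$, which is the vanishing of $\Res v_1$. So
$\gamma'$ also satisfies the hypothesis. It is a multiple of a root
only if $\alpha=\bar\alpha_i$, and then $\gamma'=-(m-1)\bar\alpha_i$.
By induction on $m$ we get $m=2$ and $\gg=sl_2$. In this case, for
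$u=a\bar\alpha_i$, the density $v_3$ is proportional to $a^4+a'^2$
modulo derivatives. Its residue at $a=z^2-2/z$ is $-24$, a
contradiction.
\end{proof}

Fix $n$ and a large integer $N>nh$. To $M_{\hat\lambda}$ at $0$ and $L$
at $1$ we add Verma modules of level zero with weights
$\mu_1,\dots,\mu_N\in\hh$ at points $y_1,\dots,y_N$. Let $U(y,\mu)$ be
the depth $n\delta$ subspace of the product. Consider functions
\begin{equation}\label{bethe}
u=\frac{\hat\lambda}z+\frac{\Lambda}{z-1}+\sum_{a=1}^N\frac{\mu_a}{z-y_a}
-\sum_{a=1}^m\frac{\alpha_{i_a}}{z-t_a},\qquad
\sum_a\alpha_{i_a}\le n\delta,
\end{equation}
with all points distinct, which satisfy the Bethe equations at the
$t_a$. If $\Lambda=\Lambda_0$ we call $u$ a \emph{Bethe function}. It
is \emph{full} if $\sum\alpha_{i_a}=n\delta$.

\begin{Lemma}\label{generic}
\begin{enumerate}
\item For $(y,\mu)$ in a dense Zariski open set, every joint eigenvalue
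on $U(y,\mu)$ is $\chi_u$ for a Bethe function $u$.
\item For every full Bethe function $u$, $\chi_u$ is a joint eigenvalue
on $U(y,\mu)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Write a joint eigenvalue as $\chi_u$ by Lemma~\ref{liouville}. There
are finitely many possible collections $(\gamma_x)$. The double poles
of (\ref{quad}) show that subtracting $\gamma_x$ does not change the
value of $C$ at $x$. So $\gamma_x=0$ at $x=0$ and, for general $\mu$,
at $x=y_a$.

At a new pole $t$ we get $(\gamma_t,\gamma_t)=2(\hat\rho,\gamma_t)$.
Hence $\bar\gamma_t\ne0$, and $\bar\gamma_t=\bar\alpha_i$ only if
$\gamma_t=\alpha_i$. The hamiltonians have no singularity at $t$.
Therefore $(\tilde u(t),\gamma_t)=0$ for the regular part $\tilde u$,
and all $\PP^{-j/h}v_j(u)$ have zero residue at $t$. For any jet of
$\phi$, these equations have codimension at least $1$ in the jets of
the $\hh$-component of $\tilde u$. If $\gamma_t$ is not a simple root,
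the codimension is at least $2$, by Lemma~\ref{collide} applied to
their terms not containing $\phi$. For large $N$ the weights $\mu$ give
arbitrary independent values to the relevant jets at all new poles,
while each new pole contributes just one parameter, its position. So
for general $(y,\mu)$ all $\gamma_t$ are simple roots. Thus $u$ has the
form (\ref{bethe}) with $\Lambda=\Lambda_0-\gamma_1$.

For fixed $\Lambda$ and $(i_a)$, let $\mathcal X$ be the variety of
solutions $(t,y,\mu)$. The Bethe equations are affine linear of rank
$m$ in $\mu$. So $\mathcal X$ is smooth and irreducible, of the same
dimension as the space of $(y,\mu)$.

Let $\Lambda\ne\Lambda_0$. The condition that $\chi_u(\HH_0)$ be an
eigenvalue of $\HH_0$ on $U(y,\mu)$ is Zariski closed in $\mathcal X$.
Suppose it holds everywhere. Dilate all $t_a$ and $y_a$ to infinity,
keeping $\mu$ bounded. In the limit $(\hat\lambda,\Lambda)$ is an
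eigenvalue of $\Xi$ on $M_{\hat\lambda}\otimes L$. So it equals
$(\hat\lambda,\nu)+\frac12(C(\nu)-C(\Lambda_0))$ for a weight $\nu$ of
$L$. By genericity $\nu=\Lambda$ and $C(\nu)=C(\Lambda_0)$, which
contradicts \cite[Proposition 11.4]{Ka}. Hence this case occurs only
over a proper subvariety of parameters. This proves (1).

Now let $\mathcal X$ parametrize the full Bethe functions. The points
where $\chi_u$ is a joint eigenvalue form a closed analytic subset,
since locally they are the points where some holomorphic matrices have
a common kernel. The diagonal Casimir operator
$\lim_{z\to\infty}2z^2\HH(z)$ has the eigenvalue
$C(\hat\lambda+\Lambda_0+\sum\mu_a-n\delta)$ on $U(y,\mu)$. For general
$(y,\mu)$ it can only come from a full Bethe function. So by (1) the
image of our subset contains an open set of parameters. A proper
analytic subset would have an image of measure zero, and (2) follows.
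\end{proof}

\begin{Lemma}\label{approx} Let $u\in\Op_n$, and fix distinct $y_a$
away from its poles. There is a sequence of full Bethe functions with
$\mu\to0$ which converges to $u$. One may take for $\mu_1$ any sequence
tending to $0$.
\end{Lemma}
\begin{proof}
Work in a small closed disc around a pole $x\ne0$ with residue $\nu$.
Suppose $(\nu,\alpha_i)<0$. Since $\Res g_i=0$, there is a meromorphic
B\"acklund transformation, and it replaces $\nu+\hat\rho$ by its
reflection in $\alpha_i$. As $\nu+\hat\rho$ has positive level, finitely
many steps make $\nu$ dominant. Its level, its class modulo the root
lattice and the value $C(\nu)$ then give $\nu=\lambda_x$. In particular
the forms $\PP^{-j/h}v_j(u)dz$ have no residue at $x\ne1$.

Run this chain backwards, adding a small general constant to $G$ at
each step. A step of type $i$ removes the poles with residue
$-\alpha_i$ and creates new ones at the zeros of $G$. These zeros are
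simple and avoid $x$ and the other poles. We obtain functions $u_x$ on
the disc which tend to $u$ on its boundary. Apart from
$\lambda_x/(z-x)$, they have only poles with residues $-\alpha_i$.
These satisfy the Bethe equations, because the monodromy is trivial.
The power sums of the poles of type $i$ are boundary integrals of
$u_x$. Hence all these poles tend to $x$, and their residues add up to
$-\gamma_x$.

Use the poles from all discs as the $t_a$ in (\ref{bethe}). In each
disc, (\ref{bethe}) differs from $u_x$ by $\sum\mu_a/(z-y_a)$ plus a
holomorphic function of level $0$ tending to $0$. The Bethe equations
hold if the $\hh$-component of this difference vanishes at all $t_a$.
This is an interpolation problem for $\mu_2,\dots,\mu_{nh+1}$. Written
in divided differences it stays nondegenerate as the $t_a$ collide, so
its solution tends to $0$.
\end{proof}

\emph{Proof of Theorem~\ref{main}.} (1). For generic $\lambda$ this
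follows from Lemma~\ref{coset} and Theorem~\ref{gaudin}(2). Both sides
are polynomials in $\lambda$.

(2). By Lemmas~\ref{coset} and~\ref{simple}, we must show that
$u\mapsto\chi_u$ is a bijection from $\Op_n$ to the set of joint
eigenvalues on $U_n$. Note that $U_n$, tensored with the highest
vectors, is a generalized eigenspace in $U(\infty,0)$ of the diagonal
Casimir operator of $M_{\hat\lambda}\otimes L$.

Let $u\in\Op_n$. By Lemmas~\ref{approx} and~\ref{generic}(2), $\chi_u$
is a limit of joint eigenvalues, so it occurs in $U(y,0)$. Letting
$y\to\infty$, we find it in $U(\infty,0)$. By (\ref{quad}) its Casimir
eigenvalue is $C(\hat\lambda+\Lambda_0-n\delta)$, so it occurs in $U_n$.

Conversely, let $\ep$ occur in $U_n$. By Lemma~\ref{simple} there is a
linear combination $A$ of hamiltonians for which $\ep(A)$ is a simple
eigenvalue on $U(\infty,0)$. Its eigenline continues holomorphically to
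a joint eigenline $l(y,\mu)\subset U(y,\mu)$ for $(y,\mu)$ near
$(\infty,0)$. Let $(y,\mu)\to(\infty,0)$ inside the open set of
Lemma~\ref{generic}(1). Along a subsequence, the poles of the
corresponding Bethe functions converge in $\mathbb P^1$. The limit
function $u$ satisfies $\chi_u=\ep$, and its monodromy around each
$x\in\cc^\times$ is trivial by continuity. The leading terms of
(\ref{quad}) at $0$, $x$ and $\infty$ give $\gamma_0=0$,
$C(\lambda_x-\gamma_x)=C(\lambda_x)$ and $\sum\gamma_x=n\delta$. So
$u\in\Op_n$.

It remains to recover $u$ from $\ep$. Fix large distinct $y_a$, and let
$e(\mu)$ be the eigenvalue of $\HH_{y_1}$ on $l(y,\mu)$. For $\mu_1=0$
the model without $y_1$ is a quotient, in which $A$ still has an
eigenvalue near $\ep(A)$. Hence $e(\mu)=0$ when $\mu_1=0$. Take any
$u\in\Op_n$ with $\chi_u=\ep$, and apply Lemma~\ref{approx} with
$\mu_1=\tau\omega$, where $\omega\in\hh$ and $0\ne\tau\to0$. The
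eigenvalues given by these Bethe functions eventually belong to
$l(y,\mu)$. So (\ref{quad}) gives
$e(\mu)=\tau(\omega,\bar u(y_1))+o(\tau)$, and therefore
$$\bar u(y_1)=\frac{\p e}{\p\mu_1}(0).$$
The right side depends only on $\ep$ and $y$. Thus $\ep$ determines
$\bar u$, and hence $u$. \qquad$\Box$

\section{Proof of Theorem~\ref{gaudin}.}
We obtain $S_j$ as a cocycle modulo total derivatives, correcting its
leading term order by order. The complex resembles that of the
holomorphic twist of four-dimensional gauge theory \cite{BGKWWY}. The
vanishing of the obstructions is in the spirit of \cite{Ge}.

For regular $J\in\hh$ and $\omega,\omega'\in\hh$ put
$$\omega*\omega'=\sum_{\alpha>0}
\frac{(\alpha,\omega)(\alpha,\omega')}{(\alpha,J)}\,\alpha.$$
Fix $j\in E$, and put $\nu=j/h$ and $D=\p-\nu\phi$. The leading terms
will be the following \emph{twisted periods}, which also occur in
another vertex algebra problem in \cite{AY}.

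\begin{Fact}\label{fs}\cite[Theorem 4.8]{FS} The polynomials
$P\in\cc[\hh]^W$ of degree $j+1$ with
$\p_\omega\nabla P=\nu\,\omega*\nabla P$ for all $\omega$ form a space
whose dimension is the multiplicity of $j$ in $E$. Those with $j<h$
generate $\cc[\hh]^W$.
\end{Fact}

Let $\Sigma_iF$ be the derivative of a differential polynomial $F(u)$
in the direction $g_i\alpha_i$, where $g_i$ is a symbol with
$\p g_i=(u,\alpha_i)g_i$.

\begin{Fact}\label{toda}\cite{FF1,FF2,EF} Let $\phi=0$. The common
kernel of $\Sigma_0,\dots,\Sigma_\ell$ consists of constants. The $v_j$
form a basis, modulo constants and $\im\p$, of the space of $F$ with
$\Sigma_iF\in\im\p$ for all $i$.
\end{Fact}

Extend $\mathcal V$ to a vertex superalgebra $\CC$ by odd generators
$\p^nc_a$ and odd central $T$-invariant generators $\p^n\eta$. The
bracket of $J$ with $c$ is (\ref{JJ}) with $c,\eta$ in place of
$J,\phi$ on the right. The $c$'s have zero brackets. The cohomological
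degree counts the odd generators.

\begin{Lemma}\label{Q} There is an odd derivation $\Q$ of $\CC$ which
commutes with $\p$ and satisfies $\Q^2=0$, $\Q\phi=\Q\eta=0$ and
\begin{align*}
\Q J_a&=\sum_b{:}c_bJ_{[b,a]}{:}+\phi\,Tc_a-\eta\,TJ_a+h\,T\p c_a,\\
\Q c_a&=\tfrac12\sum_bc_bc_{[b,a]}-\eta\,Tc_a.
\end{align*}
\end{Lemma}
\begin{proof}
We check compatibility with the brackets of generators, and $\Q^2=0$ on
generators. First ignore the term $hT\p c$, double contractions and
non-associativity. What remains are the cocycle and co-Jacobi identities
for the standard cobracket on $\hat\gg$-valued currents, with $r$-matrix
$\Xi/(z-w)$. For the ignored terms we use
$$\sum_b[[a,b],[b,a']]=h[a,a'],\qquad\sum_b([a,b],[b,a'])=2h(a,a').$$

Put $F=c_{[a,a']}+s(a,a')\eta$. In $[J_a(z)\,{}_s\,\Q J_{a'}(w)]$ the
double contraction is the second divided difference $hsF[z,w,w]$, and
$hT\p c$ contributes $-h(s+T)F[z,w,w]$. Adding the corresponding terms
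of $[\Q J_a(z)\,{}_s\,J_{a'}(w)]$, we get
$$-hT\big(c_{[a,a']}[z,w,w]+c_{[a,a']}[z,z,w]\big)
=-h(T\p c_{[a,a']})[z,w],$$
as required. The other brackets have no such terms.

In $\Q^2J_a$, reassociating ${:}(cc)J{:}$ gives
$-h\sum_bTc_b\,\p c_{[b,a]}+h\,\p\eta\,T^2c_a$. The term $hT\p c$ in
the second application of $\Q$ gives
$-h\sum_bc_b\,T\p c_{[b,a]}+h\eta\,T^2\p c_a$. Their sum cancels
$hT\p\,\Q c_a$. There are no corrections to $\Q^2c_a=0$.
\end{proof}

Symmetrization of negative modes identifies $\CC$ with the
supercommutative polynomial algebra in $\p^nT^mJ$, $\p^nT^mc$,
$\p^n\phi$, $\p^n\eta$, compatibly with $\p$ and $T$. We regard $J$ and
$c$ as $\gg$-valued. The \emph{order} of a monomial is the total number
of $T$'s in it, and a \emph{$T$-variable} is a variable with $m\ge1$.
The normally ordered product is the commutative product up to terms of
higher order. We have $\Q=\Q_0+\Q_1+\dots$, where $\Q_m$ raises the
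order by $m$. Here $\Q_0$ is the Chevalley differential for the adjoint
action of $\gg[[z,\sigma]]$ on jets $J\in\gg[[z,\sigma]]$.

Two gradings are preserved by $\Q$. One is the conformal weight, in
which $J,T,\eta$ count as $1,1,-1$. The other is the weight, in which
$J,\p,\phi$ count as $1$. All elements below are taken homogeneous for
both.

From now on we replace $\CC$ by its subalgebra of $\gg$-invariant
elements not containing undifferentiated $c$. It is stable under $\Q$,
since $[\Q,\p/\p c_a]$ is the action of $a$. We write $F\equiv0$ if
$F\in\im T+\im D$.

Let $q_1,\dots,q_\ell$ be basic invariants of $J$, and let $\Delta$ be
the invariant whose restriction to $\hh$ is the product of all roots.
Put $\A=\cc[\p^nT^mq_i,\p^n\phi]$. Let $\B$ be the algebra in the same
variables as $\CC$, with $J$ and $c$ taking values in $\hh$ and with
$\Delta$ inverted. Restriction gives a map $F\mapsto F|_\hh\in\B$ which
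kills $\im\Q_0$.

\begin{Lemma}\label{classical}
\begin{enumerate}
\item $H^0(\Q_0)=\A$.
\item Restriction induces an isomorphism
$H(\Q_0)[\Delta^{-1}]\simeq\B^W$ and is injective on $H^1(\Q_0)$.
\item Let $F$ have positive degree in $J$ and $\Q_0F\equiv0$. Then
$F\equiv F'$ with $\Q_0F'=0$, where $F'$ contains no undifferentiated
$\phi$. If $F|_\hh\equiv0$, then $F'|_\hh=0$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $G$ be the adjoint group and $\mathcal S$ the Kostant slice. By
\cite{Ko2}, the $q_i$ are coordinates on $\mathcal S$, and
$G\times\mathcal S$ maps smoothly onto the regular locus, whose
complement has codimension $3$. So each jet with regular constant term
is conjugate to a jet in $\mathcal S$. This gives (1).

After inverting $\Delta$, invariance lets us assume that the
undifferentiated $J$ lies in $\hh$. Filter by the number of
differentiated variables. The leading part of $\Q_0$ is the Koszul
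differential $\p^nT^mJ\mapsto[J,\p^nT^mc]$, $n+m>0$, which cancels all
root components. This gives the isomorphism in (2).

So a $1$-cocycle $\omega$ with zero restriction satisfies
$\Delta^m\omega=\Q_0F$ for some $m$ and $F$. Subtracting an element of
$\A$, we make $F$ vanish on jets in $\mathcal S$. If $m>0$, then $F$ is
invariant on the reduced hypersurface $\Delta=0$, where regular jets
are dense. So $F$ vanishes there, and we can divide by $\Delta$ and
lower $m$. This proves injectivity.

For (3), let $\mathsf p$ be the projection along $\im D$ onto the
polynomials without undifferentiated $\phi$. It exists because
$\nu\ne0$. Put
$$\mathsf NF=\sum_{n,m}\Big(\p^nJ,\,
(-T)^m\frac{\p(\mathsf pF)}{\p(\p^nT^mJ)}\Big).$$
This operator kills $\im T+\im D$ and commutes with restriction. By
Euler's formula, $\mathsf NF\equiv(\deg_JF)F$. It commutes with $\Q_0$,
because $\Q_0$ does not involve $\phi$, $\Q_0c$ does not involve $J$,
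and $\Q_0\p^nJ$ is linear in $J,\p J,\dots$ and free of $T$. Take
$F'=\mathsf NF/\deg_JF$.
\end{proof}

Since $\Q$ is a derivation of a filtered product, $\Q_1$ induces a
derivation $d$ of $H(\Q_0)$ with $d^2=0$. It extends uniquely to $\B^W$
and to its \'etale extension $\B$, and commutes with $T$ and $D$.

\begin{Lemma}\label{loop}
$dJ=\phi\,Tc-\p J*Tc+TJ*\p c-\eta\,TJ$.
\end{Lemma}
\begin{proof}
The symmetrization of $e^{(a,J)}$ is $e^Y|0\rangle$ with
$Y=(J_a)_{(-1)}$. Its image under $\Q$ is
$\int_0^1e^{(1-s)Y}(\Q J_a)_{(-1)}e^{sY}|0\rangle ds$. The first and
last terms of $\Q J_a$ add up to the average of the two normal
orderings. So, up to terms raising the order by at least $2$,
\begin{align*}
(\Q J_a)_{(-1)}={}&\tfrac12\sum_b\big(c_{b,-1}J_{[b,a],-1}
+J_{[b,a],-1}c_{b,-1}\big)\\
&+\sum_b\big(c_{b,-2}J_{[b,a],0}+J_{[b,a],-2}c_{b,0}\big)
+\phi c_{a,-2}-\eta J_{a,-2}.
\end{align*}
The contribution of the first line is invariant under reversal of
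words, so it has no part of order $1$. The second line gives
$$\Q_1e^{(a,J)}=e^{(a,J)}\Big((a,\phi Tc-\eta TJ)
+\tfrac12([a,\p J],[a,Tc])-\tfrac12([a,TJ],[a,\p c])\Big).$$
To apply $\Q_1$ to a polynomial $q(J)$, replace $a$ by $\p/\p J$. For
invariant $q$ and $(e_\alpha,e_{-\alpha})=1$ we have
$\p_{e_\alpha}\p_{e_{-\alpha}}q=\p_\alpha q/(\alpha,J)$ on $\hh$. So
$dq$ is the scalar product of $\nabla q$ with the stated expression.
\end{proof}

Write $T=T_0+T_1$, where $T_0$ acts only on the $T$-variables and $T_1$
raises their number by one. The polynomials of a fixed positive degree
in the $T$-variables form a free $\cc[T_0,\p]$-module. Hence, with any
coefficients, $D$ and $T_0$ are injective in positive order, and $T_0$
and $T$ are injective modulo $\im D$.

We also need the substitution $c=\sum\epsilon_i\nabla q_i(J)$, $\eta=0$,
with new odd variables $\epsilon_i$. It turns a $1$-cocycle of $\Q_0$
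into an expression with coefficients in $\A$. Indeed, this $c$ fixes
$J$, and the cocycle identity then says that the coefficients are
invariant. If $F$ has degree $0$ and $e=\delta F/\delta q$ is its
variational derivative with respect to $T$ and $D$, then the
substitution gives
\begin{equation}\label{L}
dF\equiv\sum_i\epsilon_i(\mathsf Le)_i,\qquad
\mathsf Le=-T(\mathsf Ae)-D(\mathsf Be)+\mathsf Ce.
\end{equation}
Here $\mathsf A,\mathsf B,\mathsf C$ are matrices over $\A$ of orders
$0,1,1$, and
$$\mathsf A_{im}=(\nabla q_i,\phi\nabla q_m-\p J*\nabla q_m),\qquad
\mathsf B_{im}=(\nabla q_i,TJ*\nabla q_m).$$
Thus $\mathsf L$ equals $-\mathsf AT_0$ plus terms raising the number of
$T$-variables. It is therefore injective in positive order, with
coefficients in any module on which $\det\mathsf A$ is injective.

\begin{Lemma}\label{exact} Let $\omega$ be a $1$-cocycle of $\Q_0$ of
order $n\ge2$ with $d(\omega|_\hh)\equiv0$. Then
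$\omega|_\hh\equiv dF$ for some $F\in\A$.
\end{Lemma}
\begin{proof}
Enlarge $\B$ to $\hat\B$ by allowing coefficients which are holomorphic
germs in $(J,\p J,\phi)$ at a point where $\Delta\det\mathsf A\ne0$.
We claim that $\hat\B$ has no cohomology in degree $p\ge1$ and order at
least $p$.

By Lemma~\ref{loop}, the elements $d(\p^aT^mJ)$ with $m\ge1$ can replace
the generators $\p^aT^{m+1}c$. So the differential ideal generated by
the $\p^aT^mJ$, $m\ge1$, is acyclic, as we see by filtering by its
powers. The quotient is generated by the variables of order $0$ and the
$\p^aTc$. In it the order never exceeds the degree. The part where they
are equal is the de Rham complex in the variables $\p^aJ$. The claim
follows from the Poincar\'e lemma.

Write $d(\omega|_\hh)=TK+DK'$. Then $T\,dK\in\im D$, so $dK=DK_1$ with
$dK_1=0$. Applying the claim twice, we get $K_1=dK_2$ and
$K=DK_2+dK_3$. Then $d(\omega|_\hh-TK_3)=D(K'+TK_2)$. Applying it twice
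more, we get $K'+TK_2=dK_4$ and $\omega|_\hh-TK_3-DK_4=d\hat F$. Here
$\hat F\in\hat\B$ has order $n-1\ge1$.

Let $e=\delta\hat F/\delta q$. By (\ref{L}), $\mathsf Le$ has entries in
$\A$. Injectivity of $\mathsf L$ modulo $\A[(\det\mathsf A)^{-1}]$ shows
that $e$ has entries in this localization. Let $f$ be an irreducible
factor of $\det\mathsf A$. Up to a constant,
$$\det\mathsf A=\Delta\,\phi^\ell-(\p\Delta)\phi^{\ell-1}+\dots,$$
and $\Delta,\p\Delta$ are coprime in $\A$. So $f$ depends on $\phi$. If
$e$ had a pole along $f=0$, the leading pole of $\mathsf Le$ would give
$f\mid\det(\mathsf A\,Tf+\mathsf B\,\p f)$. The coefficient of
$(\p\phi)^\ell$ in this determinant is $(\p f/\p\phi)^\ell\det\mathsf B$.
It is not divisible by $f$, since $\det\mathsf B$ is free of $\phi$ and
is nonzero at $TJ=J$. So $e$ has entries in $\A$.

The linearization of a variational derivative is self-adjoint. Hence
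$e=\delta F/\delta q$ for $F=\int_0^1\sum_iq_ie_i(sq)\,ds\in\A$. Then
$\omega|_\hh-dF$ is a total derivative in $\hat\B$, so its variational
derivative in $J$ vanishes. It has positive degree in $J$, as does every
element of $\CC$ of degree $1$ and positive order. By Euler's formula it
is a total derivative in $\B$.
\end{proof}

\begin{Lemma}\label{lift} For every $P$ from Fact~\ref{fs} there is
$X\in\mathcal V^\gg$, of weight and conformal weight $j+1$, with order
zero part $P(J)$ and $\Q X\equiv0$.
\end{Lemma}
\begin{proof}
Extend $P$ to an invariant on $\gg$. By Lemma~\ref{loop},
$$dP=-\nu^{-1}D(\nabla P,Tc)+T\big(\nu^{-1}(\nabla P,\p c)-\eta P\big).$$
By Lemma~\ref{classical}, $\Q_1P\equiv\Q_0F'$ for some $F'$. Start with
$X=P-F'$.

Suppose that $\Q X\equiv\omega_n+\omega_{n+1}+\dots$, where $\omega_m$
has order $m$ and $n\ge2$. From $\Q^2=0$ we get $\Q_0\omega_n\equiv0$
and $\Q_1\omega_n+\Q_0\omega_{n+1}\equiv0$. So we may take $\omega_n$ to
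be a cocycle, and Lemma~\ref{exact} gives $F\in\A$ with
$(\omega_n-\Q_1F)|_\hh\equiv0$. By Lemma~\ref{classical},
$\omega_n\equiv\Q_1F+\Q_0F'$ for a new $F'$. Replacing $X$ by $X-F-F'$
increases $n$. The conformal weight bounds the order, so the process
stops.
\end{proof}

\begin{Lemma}\label{screen} Let $F$ be a differential polynomial in
$\bar u,\phi$ of weight $j+1$. Suppose that $\PP^{-\nu}F(u)$ has no
residue at any pole of $u$ with residue $-\alpha_i$ satisfying the Bethe
equation. Then $F$ is a linear combination of the $v_j$ of this weight,
modulo $\im D$ and $\cc[\p^n\phi]$.
\end{Lemma}
\begin{proof}
Adjoin a variable $r$ satisfying (\ref{ric}). Since
$D(ar^m)=-mar^{m+1}$ plus a multiple of $r^m$, we can write
$$F(u-r\alpha_i)-F(u)=Rr+D\sum_{m\ge1}a_mr^m.$$
Substitute any regular $u$ and $r=g_i/\int_tg_i$. The residue at $t$
gives $R=0$. The terms linear in $r$ then give $\Sigma_iF=-D(a_1g_i)$.

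The $v_j$ also satisfy the hypothesis. By Fact~\ref{toda} we may
therefore assume that $F$ starts in degree $p\ge1$ with respect to
$\phi$. Let $F_p\in\mathcal U\otimes\mathcal K_p$ be its initial term,
where $\mathcal U=\cc[\p^n\bar u]$ and $\mathcal K_p$ is the degree $p$
part of $\cc[\p^n\phi]$. Let
$\Sigma:\mathcal U\to\bigoplus\mathcal Ug_i$ be the sum of the
$\Sigma_i$ at $\phi=0$. Taking initial terms gives $\Sigma F_p=\p K$ for
some $K$.

The $\cc[\p]$-module $\mathcal K_p$ is free, so $\p$ is injective on
$\operatorname{Coker}\Sigma\otimes\mathcal K_p$. Hence $K=\Sigma K'$,
and $F_p-\p K'\in\mathcal K_p$ by Fact~\ref{toda}. Subtracting $DK'$ and
this element from $F$ increases $p$. The weight bounds $p$, which
finishes the proof.
\end{proof}

\emph{Proof of Theorem~\ref{gaudin}.} (1). We prove this for all the
elements $X$ of Lemma~\ref{lift}. Let $\vartheta$ be an odd constant.
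The substitution $c_a=\vartheta a^{(x)}/(z-x)$,
$\eta=\vartheta k_x/(z-x)$ extends the homomorphism $X\mapsto X(z)$ to
the odd generators. Put
$$m_{xy}=\sum_b{:}b^{(x)}[b,a]^{(y)}{:}+k_yTa^{(x)}-k_xTa^{(y)}.$$
Then $\Theta_{xy}a^{(y)}=-\Theta_{xy}a^{(x)}=m_{xy}$ for $y\ne x$, and
$m_{xx}=hTa^{(x)}$. Hence
$$(\Q J_a)(z)=\vartheta\sum_{y\ne x}\frac{m_{xy}}{(z-x)(z-y)}
=-\vartheta H_xJ_a(z).$$
Both sides are derivations, so $(\Q X)(z)=-\vartheta H_xX(z)$.
Integrating $\Q X\equiv0$ over $\Gamma$ gives $H_xX(\Gamma)\in T\VV$.

Next, let $X,X'$ correspond to $P,P'$ and exponents $j,j'$. Take two
copies of the generators, at independent points $z$ and $w$, over the
ring $\cc[(z-w)^{\pm1}]$. Define the brackets between the copies by the
same formulas. The proof of Lemma~\ref{Q} and assertions (1), (3) of
Lemma~\ref{classical} apply to this algebra. Now $\equiv$ is taken
modulo $T$, $D_z=\p_z-\nu\phi(z)$ and $D_w=\p_w-\nu'\phi(w)$, and
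$\mathsf p$ removes both $\phi(z)$ and $\phi(w)$.

The element $Y=X(z)_{(0)}X'(w)$ satisfies $\Q Y\equiv0$. Its order zero
part is
$$-\frac{\big(J(z)-J(w),[\nabla P(J(z)),\nabla P'(J(w))]\big)}{z-w}=0.$$
Suppose $Y\equiv Y_n+Y_{n+1}+\dots$ with $n\ge1$. We may take $Y_n$ to
be a polynomial in the jets of $q(z),q(w)$ whose coefficients contain no
undifferentiated $\phi$. Then $dY_n\equiv0$. By (\ref{L}),
$\mathsf L(\delta Y_n/\delta q(z))$ lies in $\im D_w$. It does not
contain $\phi(w)$, so it is zero. Injectivity of $\mathsf L$ gives
$\delta Y_n/\delta q(z)=0$, and likewise for $w$. So $Y_n\equiv0$, and
by induction $Y\equiv0$.

In $\VV/T\VV$ we thus have $X(z)_{(0)}X'(w)=D_zK+D_wK'$, where $K,K'$
are rational in $z,w$ and polynomial in the levels. Since contours may
intersect, we must remove the poles of $K,K'$ at $z=w$. A change
$(K,K')\mapsto(K+D_wR,K'-D_zR)$ makes $K'$ equal to $\kappa(w)/(z-w)$
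plus a term regular on the diagonal. The left side is regular there.
Hence $K$ has the same polar part, and $\kappa'=(\nu+\nu')\phi\kappa$.
The terms of highest degree in the levels give $\kappa=0$. Now we can
integrate over $\Gamma\times\Gamma'$, and we obtain
$[X(\Gamma)_{[0]},X'(\Gamma')_{[0]}]=0$.

(2), (3). The operator $X_{[0]}$ preserves weights. So it acts on the
highest vector of the universal Verma module for the modes of
$\p^nJ_a$ by a differential polynomial $F_X(\bar u,\phi)$ of weight
$j+1$. By specialization, $X(z)_{[0]}$ acts on a product of singular
vectors by $F_X(u)$. Setting $\phi$ and all derivatives to zero makes
the modes commute and turns $F_X$ into $P(\bar u)$.

Let $\tilde u=\sum\lambda_x/(z-x)$, and suppose that
$(\tilde u,\alpha_i)$ vanishes at $t\notin Z$ but not identically. Put
$u=\tilde u-\alpha_i/(z-t)$, and let $v$ be the highest vector of
$\bigotimes M_{\lambda_x}$. By the usual one-root Bethe ansatz,
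$\sum_xf_i^{(x)}v/(t-x)$ is an eigenvector of $\HH(z)$ with eigenvalue
$$\chi_u(\HH(z))=\chi_{\tilde u}(\HH(z))-\frac{(\tilde u,\alpha_i)}{z-t}.$$
Extend this to a joint eigenvalue in depth $\alpha_i$. The formula
determines $t$, so by Lemma~\ref{liouville} the extension is $\chi_u$.
For a small circle $\Gamma$ around $t$ we have $X(\Gamma)=0$. Hence
$\PP^{-\nu}F_X(u)$ has no residue at $t$. Our functions $\tilde u$
realize all finite jets satisfying the Bethe equation, so
Lemma~\ref{screen} applies to $F_X$.

We obtain a linear map from the space of Fact~\ref{fs} to the span of
the $v_j$ of weight $j+1$. It is injective, because $P$ is recovered by
taking $\phi=0$ and $\bar u$ constant. The dimensions agree, so it is
bijective, and (3) follows. Finally, choose $X$ with
$F_X\in v_j+\kappa_j+\im D$, where $\kappa_j\in\cc[\p^n\phi]$. Then
$S_j=X-\kappa_j$ satisfies (1) and (2). \qquad$\Box$

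\end{document}
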